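\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\im}{\sqrt{-1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\oN}{\overline N}

\begin{document}
\title[Steady solitons without stability]{Steady K\"ahler--Ricci solitons on canonical bundles without stability assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Fano manifold of dimension $n\geq2$ which has a smooth anticanonical divisor. We show that the total space of $K_M$ carries complete steady K\"ahler--Ricci solitons, whether or not $M$ is K-stable. They are obtained as limits of twisted solitons on a compactification. We also obtain continuous families of steady solitons on $\CC^{n+1}$ with only a circle of continuous holomorphic symmetries, and an ancient K\"ahler--Ricci flow on $M$ which comes out of the Tian--Yau metric.
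\end{abstract}
\maketitle

\section{Introduction}

A steady gradient K\"ahler--Ricci soliton on a complex manifold $N$ consists of a K\"ahler metric $\omega$ and a real holomorphic gradient vector field $X$ with
\begin{equation}\label{eq:steady}
\Ric(\omega)=L_X\omega .
\end{equation}
Complete examples have been constructed by Hamilton \cite{Ham}, Cao \cite{Cao96}, Pedersen--T{\o}nnesen-Friedman--Valent \cite{PTV}, Dancer--Wang \cite{DW}, Biquard--Macbeth \cite{BM}, Sch\"afer \cite{Sch}, Apostolov--Cifarelli \cite{AC} and Chan--Conlon--Lai \cite{CCL}, among others. The basic spaces are $\CC^{n+1}$ and the canonical bundle $K_M$ of a Fano manifold $M$. If $M$ is K\"ahler--Einstein, a soliton on $K_M$ is given by the Calabi ansatz. The most general existence theorem known to us is that of Conlon--Deruelle \cite{CD}, who treat every K\"ahler class on an equivariant crepant resolution of a Ricci-flat K\"ahler cone.

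These constructions on $K_M$ start from a canonical metric on $M$ or on the cone over $M$, and so they require a K-stability condition. For shrinking solitons such a condition is really necessary, see Sun--Zhang \cite{SZ}, Cifarelli--Esparza \cite{CE} and Esparza--Zhang \cite{EZ}. Here we study the corresponding question for steady solitons: \emph{can $K_M$ carry a complete steady soliton when neither $M$ nor its cone has a canonical metric?} To our knowledge this has been open for every such $M$.

Throughout, $M$ is a Fano manifold of dimension $n\geq 2$, and $s\in H^0(M,-K_M)$ is a section whose divisor $D$ is smooth. By Tian--Yau \cite{TY}, $U=M\setminus D$ has a complete Ricci-flat K\"ahler metric $\omega_{TY}$ with volume form $|s|^{-2}$. We consider two cases at the same time:
\begin{enumerate}
\item[(i)] $\pi:N\to M$ is the total space of $K_M$, and $a>0$ is any number;
\item[(ii)] $M=\PP^n$, $N=\CC^{n+1}$ and $a=0$.
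\end{enumerate}
The section $s$ defines a holomorphic function $w$ on $N$. It is linear on the fibres in case (i), and it is a homogeneous polynomial of degree $n+1$ in case (ii). The set $N^\circ=\{w\neq0\}$ is $\CC^*\times U$ in case (i), and a finite cyclic cover of it in case (ii). Put $y=\log|w|^2$. Let $F_h$ be the real dilation of $N$ with $y\circ F_h=y+h$, and let $X$ be the generator of this flow. Our first main result is the following.

\begin{thm}\label{thm:main}
In both cases, $N$ carries a complete $S^1$-invariant K\"ahler metric $\omega_s$ solving \eqref{eq:steady}, where $X=\frac12\nabla f$ for a proper function $f\geq0$. In case (i), $[\omega_s]=2\pi a\,\pi^*c_1(M)$. Furthermore,
\begin{equation}\label{eq:asym}
F_h^*\omega_s\longrightarrow \im\,\partial y\wedge\bar\partial y+\omega_{TY}\quad\text{in }C^\infty_{loc}(N^\circ)\text{ as }h\to+\infty .
\end{equation}
\end{thm}

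Smooth anticanonical divisors exist on all del Pezzo surfaces, on all Fano threefolds by Shokurov \cite{Sho}, and whenever $|-K_M|$ is free. So we have the following corollary.

\begin{cor}
If $\dim M$ is $2$ or $3$, or if $|-K_M|$ is base point free, then $K_M$ carries a complete steady gradient K\"ahler--Ricci soliton.
\end{cor}

This includes Tian's threefolds \cite{Tian}, which have no K\"ahler--Einstein metric and no nonzero holomorphic vector field. The next theorem shows that our solitons differ from the classical ones also when $M$ is K\"ahler--Einstein.

\begin{thm}\label{thm:sym}
If $(N,\omega_s)$ and $(N,\omega_{s'})$ are holomorphically isometric, then $s'=e^{\im\vartheta}\gamma_*s$ for some $\gamma\in\Aut(M)$ and $\vartheta\in\RR$. The circle has finite index in the group of holomorphic isometries of $\omega_s$. In particular, for $n\geq2$, $\CC^{n+1}$ carries continuous families of non-toric complete steady solitons with the same vector field as Cao's soliton.
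\end{thm}

The K\"ahler quotients of a steady soliton satisfy an elliptic version of the K\"ahler--Ricci flow, compare La Nave--Tian \cite{LT}. Accordingly, our main estimate also produces ancient flows.

\begin{thm}\label{thm:ancient}
There is a smooth solution $\omega(t)\in-2\pi t\,c_1(M)$, $t\in(-\infty,0)$, of $\partial_t\omega=-\Ric(\omega)$ on $M$ such that $\omega(t)\to\omega_{TY}$ in $C^\infty_{loc}(U)$ as $t\to-\infty$. Its scalar curvature $S$ satisfies
\[
\limsup_{t\to-\infty}\,|t|^{1-n}\max_M S(t)>0 .
\]
\end{thm}

\begin{rem}
Theorem \ref{thm:ancient} is a higher dimensional analogue of the King--Rosenau solution on $\PP^1$, which comes out of the flat cylinder. Compact ancient Ricci flows coming out of other Ricci-flat spaces were found by Takahashi \cite{Tak} and Brendle--Kapouleas \cite{BrK}. Biquard--Guenancia \cite{BG} obtained $\omega_{TY}$ as a limit of conical K\"ahler--Einstein metrics.
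\end{rem}

\begin{rem}
We do not remove the hypothesis that a smooth anticanonical divisor exists. The classes in Theorem \ref{thm:main} are the compactly supported K\"ahler classes of $K_M$. They exhaust the K\"ahler classes only when $b_2(M)=1$.
\end{rem}

We follow the scheme used by Jin--Liu--Zhang \cite{JLZ} for conical solitons on Fano manifolds. The desired metric is a limit of smooth twisted solitons
\begin{equation}\label{eq:twisted}
\Ric(\omega)=\beta\omega+\eta+L_X\omega ,
\end{equation}
where $\eta$ is a semipositive regularization of a current. Semipositivity gives a lower bound for $\Ric(\omega)-L_X\omega$ which is independent of the regularization. In \cite{JLZ}, the range of admissible cone angles is then enlarged by interpolating between a functional which is singular along $D$ and a smooth one. We take $\beta\to0^-$ on a compactification of $N$, and we interpolate potentials in place of functionals. A truncation of the Tian--Yau potential is combined with a fixed reference potential, with a weight that decays at infinity. The resulting subsolution takes over the role of stability. Limits of singular solitons have recently been used by Wang--Zhu \cite{WZ} to construct complete shrinking solitons.

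The paper is organized as follows. Section 2 sets up the equation and collects the results we quote. In Section 3 we construct the subsolution. In Section 4 we solve the twisted equations and estimate their solutions. Theorem \ref{thm:main} is proved in Section 5, and Theorems \ref{thm:sym} and \ref{thm:ancient} in Section 6.

\section{Some potentials on the canonical bundle}

We write $dd^c=\im\partial\bar\partial$ and $m=n+1$. Let $\Omega=s^{-1}$, a holomorphic $n$-form on $U$, and let $dV=(\im)^{n^2}\Omega\wedge\overline\Omega$. Fix a Hermitian metric $H$ on $-K_M$ whose curvature is a K\"ahler form $\omega_0$. In case (ii) we take the Fubini--Study metric. We scale $H$ so that
\[
\rho=-\log|s|_H^2\geq2 .
\]
Then $dd^c\rho=\omega_0$ on $U$, and $e^{-\rho}dV$ extends to a smooth volume form on $M$.

\begin{thm}[\cite{TY}; see also {\cite[Section 3]{HSVZ}}]\label{thm:TY}
There are a smooth function $\varphi_0$ on $U$ and constants $A,C_0>0$ such that $\omega_{TY}=dd^c\varphi_0$ is a complete K\"ahler metric and
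\begin{equation}\label{eq:TY}
(dd^c\varphi_0)^n=dV,\qquad |\varphi_0-A\rho^{1+\frac1n}|\leq C_0\rho^{\frac1n}.
\end{equation}
\end{thm}

In these references the difference $\varphi_0-A\rho^{1+1/n}$ is bounded, for a suitable $H$. Changing $H$ changes $\rho$ by a bounded function, so \eqref{eq:TY} holds for every $H$.

Our reference potential is $\varphi_1=\rho+\rho^{-1}$. We have
\[
dd^c\varphi_1=(1-\rho^{-2})\,\omega_0+2\rho^{-3}\im\,\partial\rho\wedge\bar\partial\rho .
\]
Since $D$ is smooth, $\im\,\partial\rho\wedge\bar\partial\rho\wedge\omega_0^{n-1}\geq c\,dV$ near $D$. Hence
\begin{equation}\label{eq:ref}
(dd^c\varphi_1)^n\geq c\rho^{-3}dV\quad\text{on }U.
\end{equation}
After adding a constant to $\varphi_0$, we assume that $\varphi_0\geq\varphi_1$.

We now pass to $N$. Let $d=1$ in case (i) and $d=n+1$ in case (ii). Put $\sigma=y+\rho$. Then $e^{\sigma/d}$ is a squared Hermitian norm on the fibres of $K_M$, respectively on $\CC^{n+1}$. An $S^1$-invariant function on $N^\circ$ is a function of $(y,z)\in\RR\times U$, and $X=\partial_y$. The form
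\[
\nu=m\,e^y\,\im\,\partial y\wedge\bar\partial y\wedge dV
\]
is a constant multiple of the squared modulus of the standard nowhere vanishing holomorphic $m$-form on $N$, and $F_h^*\nu=e^h\nu$.

We look for $\Phi=a\rho+u$ with $u\in C^\infty(N)$ invariant, such that $\omega=dd^c\Phi$ extends to a K\"ahler form on $N$ and
\begin{equation}\label{eq:MA}
(dd^c\Phi)^m=e^{-X\Phi}\nu .
\end{equation}
For an invariant K\"ahler potential $\Phi$, the function $f=X\Phi$ satisfies
\[
L_X\omega=dd^cf,\qquad X=\tfrac12\nabla f,\qquad |\nabla f|^2=2Xf .
\]
So \eqref{eq:MA} implies \eqref{eq:steady}. On $N^\circ$, equation \eqref{eq:MA} has the solution
\[
\Phi_0=\tfrac12y^2+\varphi_0 .
\]

Let $\oN=\PP(K_M\oplus\mathcal O)$ in case (i) and $\oN=\PP^{n+1}$ in case (ii). For $R>0$ set
\[
\lambda=d\log(1+e^{\sigma/d}),\qquad \Psi_R=a\rho+R\lambda,\qquad b=1+\tfrac1d .
\]
Then $dd^c\Psi_R$ extends to a K\"ahler form $\omega_R$ on $\oN$, and $e^{-b\lambda}\nu$ extends to a smooth volume form on $\oN$. Since $0\leq\lambda\leq|y|+\rho+C$, \eqref{eq:TY} shows that
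\begin{equation}\label{eq:proper}
\Phi_0-\Psi_R\to+\infty\quad\text{at }\oN\setminus N^\circ .
\end{equation}

\begin{dfn}
$\cP_R$ is the set of plurisubharmonic functions $\Phi$ on $N^\circ$ such that $\Phi-\Psi_R$ is bounded above. Equivalently, $\Phi-\Psi_R$ extends to an $\omega_R$-plurisubharmonic function on $\oN$. We call $\Phi\in\cP_R$ \emph{smooth} if this extension is smooth, and \emph{K\"ahler} if moreover $dd^c\Phi$ extends to a K\"ahler form on $\oN$.
\end{dfn}

The set $\cP_R$ is convex, increases with $R$, and is preserved by $F_h^*$. A prime will always denote a derivative with respect to the variable $x$ introduced next, unless it is applied to a function of one variable.

\begin{lem}\label{lem:Leg}
Let $\Phi\in\cP_R$ be invariant and K\"ahler. Then $0\leq X\Phi\leq R$, and $X\Phi\leq C_\Phi e^{\sigma/d}$. Define
\[
\psi(x,z)=\inf_y\big(\Phi(y,z)-xy\big),\qquad 0<x<R .
\]
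Then $\psi-(a+x)\rho$ extends to a smooth function on $(0,R)\times M$ which is bounded below. At the unique $y$ with $X\Phi(y,z)=x$ we have $\psi'=-y$, $\psi''<0$ and
\begin{equation}\label{eq:Leg}
\frac{(dd^c\Phi)^m}{\nu}=\frac{e^{-y}}{-\psi''}\,\frac{(dd^c_z\psi)^n}{dV}.
\end{equation}
\end{lem}

\begin{proof}
Away from the fixed points of $S^1$, $u=\Phi-a\rho$ is a smooth function of $(\sigma,z)\in\RR\times M$. It is strictly convex in $\sigma$, and $u-R\lambda$ is bounded. So $Xu$ increases from $0$ to $R$ along each orbit. It is smooth and nonnegative on $\oN$ and vanishes where $e^{\sigma/d}=0$, hence it is $O(e^{\sigma/d})$.

We have $\psi-(a+x)\rho=\inf_\sigma(u-x\sigma)$. This function is smooth by the implicit function theorem, and it is bounded below because $R\lambda\geq x\sigma$. Finally, $\Phi_{yy}=-1/\psi''$ and $\psi_{j\bar k}=\Phi_{j\bar k}-\Phi_{jy}\Phi_{y\bar k}/\Phi_{yy}$. This gives \eqref{eq:Leg}.
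\end{proof}

\begin{lem}\label{lem:CL}
Let $\theta$ and $\omega$ be K\"ahler forms on $\oN$ with $\Ric(\omega)-L_X\omega\geq-\omega-K\theta$, where $K\geq0$. Then
\[
(\Delta_\omega+X)\log\tr_\omega\theta\geq-C-C\tr_\omega\theta ,
\]
where $\Delta_\omega=\tr_\omega dd^c$ and $C$ depends only on $\theta$, $X$ and $K$.
\end{lem}

\begin{proof}
Write $T=\tr_\omega\theta$. The Chern--Lu inequality \cite{Lu} reads
\[
\Delta_\omega\log T\geq T^{-1}\langle\Ric(\omega),\theta\rangle_\omega-CT .
\]
We also have $XT=-\langle L_X\omega,\theta\rangle_\omega+\tr_\omega L_X\theta$ and $L_X\theta\geq-C\theta$. Add these and use $|\theta|^2_\omega\leq T^2$.
\end{proof}

We will use two local regularity results.

\begin{thm}\label{thm:reg}
\begin{enumerate}
\item {\rm(Y.~Wang \cite{W1})} Let $u$ be a continuous plurisubharmonic weak solution of $\det(u_{j\bar k})=g$, where $g$ is positive and H\"older continuous. If $\Delta u$ is bounded, then $u\in C^{2,\alpha}_{loc}$ for some $\alpha>0$, with interior estimates.
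\item {\rm(Savin \cite{Sav}, Y.~Wang \cite{W2})} Let $u_i$ and $u$ be smooth strictly plurisubharmonic solutions of $\det(u_{j\bar k})=G(z,Du)$, where $G$ is smooth and positive. If $u_i\to u$ locally uniformly, then $u_i\to u$ in $C^\infty_{loc}$. The same holds for the equation $\partial_tu=\log\det(u_{j\bar k})-g(z)$ with $g$ smooth.
\end{enumerate}
\end{thm}

The second statement is the small perturbation theorem applied to $u_i-u$, followed by Schauder estimates.

\section{A family of subsolutions}

By \eqref{eq:Leg}, after the substitution $\psi=\chi-x^2/2$, equation \eqref{eq:MA} becomes
\[
(dd^c_z\chi)^n=(1-\chi'')e^{-\chi'}dV .
\]
The function $\varphi_0$ is a solution which does not depend on $x$, but it grows too fast along $D$. We need a subsolution below it which grows like $(a+x)\rho$.

\begin{prop}\label{prop:sub}
For every $a\geq0$ there is a smooth function $\chi$ on $(0,\infty)\times U$, strictly plurisubharmonic in $z$, with the following properties.
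\begin{enumerate}
\item $\chi-(a+x)\rho$ extends continuously to $[0,\infty)\times M$. For each $x>0$ it has the form $\alpha_1(x)+\alpha_2(x)\rho^{-1}$ near $D$, with $\alpha_2(x)>0$.
\item $\chi\leq\varphi_0$, and $\chi(x,\cdot)\to\varphi_0$ locally uniformly on $U$ as $x\to\infty$.
\item $(dd^c_z\chi)^n\geq(1+|\chi''|)\,e^{-\chi'}dV$.
\item $|\chi''|\leq Cx^{n+1}$ for $x\geq1$, and $\chi'-\rho\geq-(n+2)\log x-C$ for $x\leq1$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, $c$ and $C$ denote positive constants independent of $x$, $z$ and the parameter $t$ below.

\textbf{Step 1: truncation of $\varphi_0$.}
Choose a smooth function $0\leq\zeta\leq1$ on $(0,\infty)$ which equals $1$ on $(0,4]$ and $0$ on $[5,\infty)$. Define $G$ by
\[
G(r)=Ar^{1+\frac1n}\ \text{ for }r\leq4,\qquad nr\,G''=\zeta\, G' .
\]
Then $G$ is increasing and convex, and $Ar\leq G(r)\leq Ar^{1+1/n}$ for $r\geq1$. For $r\geq5$ we have $G(r)=\kappa r-\kappa_1$, with constants $\kappa>0$ and $\kappa_1$. The function $(n+1)G-nrG'$ vanishes on $(0,4]$ and has derivative $(1-\zeta)G'$, so it is nonnegative.

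Choose $\xi\in C_c^\infty((\frac14,4))$ with $\xi=-1$ on $[\frac12,1]$ and $\xi=1$ on $[2,3]$. For large $t$, put $r=\rho/t^n$ and
\[
B_t=t^{n+1}G(r)+(2C_0+2)\,t\,\xi(r).
\]
Since $G'$ and $G''$ are positive on $[\frac12,4]$, $B_t$ is an increasing convex function of $\rho$ on $\{r\geq\frac12\}$ when $t$ is large. So it is plurisubharmonic there. By \eqref{eq:TY},
\[
B_t-\varphi_0\leq-2\ \text{ if }\tfrac12\leq r\leq1,\qquad B_t-\varphi_0\geq2\ \text{ if }2\leq r\leq3 .
\]
Let $E$ be a smooth convex function on $\RR$ with $E(v)=\max(v,0)$ for $|v|\geq1$. Define
\[
V_t=\begin{cases}\varphi_0,& r\leq1,\\ \varphi_0+E(B_t-\varphi_0),&\frac12\leq r\leq3,\\ B_t,& r\geq2.\end{cases}
\]
This function is smooth in $(t,z)$ and plurisubharmonic in $z$. We have
\[
\partial_tB_t=t^n\big((n+1)G-nrG'\big)+(2C_0+2)(\xi-nr\xi').
\]
This is bounded below, and it is bounded for $r\leq4$. Since $0\leq E'\leq1$, we obtain
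\begin{align}
&\partial_tV_t\geq-C,\qquad At\rho-Ct\leq V_t\leq\varphi_0+C\rho^{\frac1n}&&\text{if }r\geq1,\label{eq:V1}\\
&|V_t|+|\partial_tV_t|+|\partial_t^2V_t|\leq Ct^{n+1}&&\text{if }r\leq5,\label{eq:V2}\\
&V_t=\kappa t\rho-\kappa_1t^{n+1}&&\text{if }r\geq5.\label{eq:V3}
\end{align}

\textbf{Step 2: interpolation for large $x$.}
Put $\tau=a+x$ and $\mu=\tau^{-3/2}$. Define $t=t(\tau)$ by
\[
(1-\mu)\kappa t+\mu=\tau .
\]
For large $\tau$, $t$ is comparable to $\tau$, $t'$ is positive, and $t'$ and $t''$ are bounded. Set
\[
\chi_1=(1-\mu)V_t+\mu\varphi_1-8n\tau^{-1/2}.
\]
By \eqref{eq:V3}, for $r\geq5$ we have
\[
\chi_1=\tau\rho+\mu\rho^{-1}-(1-\mu)\kappa_1t^{n+1}-8n\tau^{-1/2}.
\]
Together with \eqref{eq:V2}, this shows that $\chi_1-\tau\rho$ and its first two $x$-derivatives are $O(\tau^{n+1})$ on $U$. Clearly $\chi_1\to\varphi_0$ locally uniformly as $\tau\to\infty$. We claim that $\chi_1\leq\varphi_0$, and that $\chi_1$ satisfies (3), for $\tau\geq\tau_0$, where $\tau_0>a+1$ is large.

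\emph{Case 1: $\rho\leq t^n$.} Here $\chi_1=\varphi_0-\mu(\varphi_0-\varphi_1)-8n\tau^{-1/2}\leq\varphi_0$, and
\[
\chi_1'=\tfrac32\tau^{-5/2}(\varphi_0-\varphi_1)+4n\mu,\qquad |\chi_1''|\leq\frac5{2\tau}\,\chi_1' .
\]
So for $\tau\geq5$,
\[
(1+|\chi_1''|)e^{-\chi_1'}\leq e^{-\chi_1'/2}\leq e^{-2n\mu}\leq(1-\mu)^n .
\]
Since $dd^c\chi_1\geq(1-\mu)dd^c\varphi_0$, (3) follows.

\emph{Case 2: $\rho\geq t^n$.} Here $\tau\leq C\rho^{1/n}$. By \eqref{eq:V1}, $V_t-\varphi_1\geq c\tau\rho$ for large $\tau$. As $n\geq2$, we get
\begin{align*}
\chi_1&\leq V_t-\mu(V_t-\varphi_1)\leq\varphi_0+C\rho^{1/2}-c\rho^{3/4},\\
\chi_1'&\geq\tfrac32\tau^{-5/2}(V_t-\varphi_1)-C\geq c\tau^{-3/2}\rho-C\geq c\rho^{1/4}-C .
\end{align*}
Moreover $|\chi_1''|\leq C\rho^2$, and by \eqref{eq:ref},
\[
(dd^c\chi_1)^n\geq c\mu^n\rho^{-3}dV\geq c\rho^{-5}dV .
\]
Both assertions of the claim therefore hold when $\rho$ is large. Since $\rho\geq t^n$, they hold when $\tau$ is large.

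\textbf{Step 3: extension to small $x$.}
Let $\zeta_1(\tau)\in[0,1]$ be smooth, equal to $0$ for $\tau\leq\tau_0$ and to $1$ for $\tau\geq\tau_0+1$. Put
\[
\chi_2=\zeta_1\chi_1+(1-\zeta_1)\tau\varphi_1,\qquad x_1=\tau_0+1-a .
\]
On $(0,x_1]\times U$, the function $\chi_2-\tau\rho$ and its first two $x$-derivatives are bounded, and $dd^c\chi_2\geq cx\,dd^c\varphi_1$. Hence on this set
\begin{equation}\label{eq:small}
\chi_2\leq\varphi_0+C,\qquad (dd^c\chi_2)^n\geq cx^n\rho^{-3}dV\geq cx^n(1+|\chi_2''|)e^{-\chi_2'}dV .
\end{equation}
For a constant $L\geq n+2$, define
\[
q(x)=-\log(1-e^{-x}),\qquad g(x)=L\int_x^\infty q,\qquad \chi=\chi_2-g .
\]
Then $g'=-Lq$ and $g''=L(e^q-1)$. So
\[
(1+g'')e^{g'}\leq\min\{1,\ L(1-e^{-x})^{L-1}\}.
\]
For $x\leq x_1$, the right side is at most $L(1-e^{-x_1})^{L-1-n}x^n$. We also have
\[
(1+|\chi''|)e^{-\chi'}\leq(1+|\chi_2''|)e^{-\chi_2'}\cdot(1+g'')e^{g'} .
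\]
Choose $L$ large. Then (3) and $\chi\leq\varphi_0$ follow from \eqref{eq:small} for $x\leq x_1$, and from Step 2 for $x\geq x_1$. The function $g$ is continuous on $[0,\infty)$ and tends to $0$ at infinity, and $q\geq-\log x$. This gives (1), (2) and (4).
\end{proof}

\begin{rem}\label{rem:J}
If $v\in C^\infty(M)$ and $x>0$, then $\chi(x,\cdot)-(a+x)\rho-v$ cannot attain its maximum on $D$. Indeed, along a curve transverse to $D$, the term $\alpha_2(x)\rho^{-1}$ dominates the variation of $v$, which is $O(|s|_H)$. This device goes back to Jeffres \cite{Jef}.
\end{rem}

\section{Existence and estimates for the twisted K\"ahler--Ricci solitons}

Fix $\ep,\delta\in(0,1)$ and $R\geq16/\ep$, and put $\ell=b/\ep$. Note that $\ell\leq R$. The twisting current comes from the envelope
\[
P=\sup\{\Phi\in\cP_{R+\ell}\mid\Phi\leq\Phi_0\}.
\]
For $h\in\RR$ we write $A_h\Phi=\frac12(F_h^*\Phi+F_{-h}^*\Phi)$.

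\begin{lem}\label{lem:env}
There is a smooth invariant $\widehat\Phi\in\cP_{R+\ell}$ with $P\leq\widehat\Phi\leq P+\delta$. It satisfies
\begin{gather}
\chi(x,z)-\tfrac12x^2+xy\leq\widehat\Phi\leq\Phi_0+\delta\qquad(0<x\leq R+\ell),\label{eq:hat1}\\
A_h\widehat\Phi\leq\widehat\Phi+\tfrac12h^2+\delta .\label{eq:hat2}
\end{gather}
\end{lem}

\begin{proof}
The $\omega_{R+\ell}$-plurisubharmonic functions lying below $\Phi_0-\Psi_{R+\ell}$ are uniformly bounded above, say by $C$. Hence $P-\Psi_{R+\ell}$ is the envelope of
\[
Q=\min(\Phi_0-\Psi_{R+\ell},C),
\]
which is continuous on $\oN$ by \eqref{eq:proper}. In particular, $P$ belongs to $\cP_{R+\ell}$ and is invariant.

By \cite{BK}, there are smooth $\omega_{R+\ell}$-plurisubharmonic functions $u_i$ decreasing to $P-\Psi_{R+\ell}$. We may average them over $S^1$. By Dini's theorem, $u_i\leq Q+\delta$ for large $i$. Then $u_i-\delta\leq P-\Psi_{R+\ell}$, and we take $\widehat\Phi=\Psi_{R+\ell}+u_i$.

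For fixed $x\leq R+\ell$, the left side of \eqref{eq:hat1} belongs to $\cP_{R+\ell}$ and is at most $\Phi_0$, by Proposition \ref{prop:sub}(1),(2). So it is at most $P$. Similarly, $A_h\Phi_0=\Phi_0+h^2/2$ gives $A_hP\leq P+h^2/2$, and \eqref{eq:hat2} follows.
\end{proof}

We consider the equation
\begin{equation}\label{eq:TMA}
(dd^c\Phi)^m=e^{-X\Phi+\ep(\Phi-\widehat\Phi)}\nu
\end{equation}
for an invariant K\"ahler potential $\Phi\in\cP_R$. Since $\ep\ell=b$, the right side is a smooth volume form on $\oN$. A solution $\omega=dd^c\Phi$ is a twisted soliton \eqref{eq:twisted} on $\oN$, with
\begin{equation}\label{eq:eta}
\beta=-\ep,\qquad\eta=\ep\,dd^c\widehat\Phi\geq0 .
\end{equation}

\begin{prop}
Equation \eqref{eq:TMA} has a solution.
\end{prop}

\begin{proof}
This is the standard continuity method, compare \cite{Zhu}. With $u=\Phi-\Psi_R$, the equation is the case $t=1$ of
\[
(\omega_R+dd^cu)^m=e^{-Xu+\ep u+tg}\omega_R^m,\qquad t\in[0,1],
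\]
for some smooth invariant function $g$. At $t=0$, $u=0$ is a solution. The linearized operator $\Delta_\omega+X-\ep$ is invertible on invariant H\"older spaces, which gives openness.

The maximum principle gives $|u|\leq\sup|g|/\ep$, and Lemma \ref{lem:Leg} gives $|Xu|\leq R$. Lemma \ref{lem:CL} applies with $\theta=\omega_R$ and a constant $K$ independent of $t$. Since
\[
(\Delta_\omega+X)u=m-\tr_\omega\omega_R+Xu,
\]
the maximum principle for $\log\tr_\omega\omega_R-C'u$, with $C'$ large, bounds $\tr_\omega\omega_R$. So $\omega$ is uniformly equivalent to $\omega_R$, and $u$ is bounded in $C^{1,\alpha}$. Theorem \ref{thm:reg}(1) and Schauder estimates give closedness.
\end{proof}

In the rest of this section, $\Phi$ denotes a solution of \eqref{eq:TMA}.

\begin{prop}\label{prop:upper}
We have
\[
\Phi\leq\Phi_0+\delta,\qquad \Phi\leq\widehat\Phi+\delta,\qquad A_h\Phi\leq\Phi+\tfrac12h^2+\delta .
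\]
\end{prop}

\begin{proof}
By \eqref{eq:proper}, $\Phi-\Phi_0$ attains its maximum in $N^\circ$. At that point $X\Phi=X\Phi_0$ and $dd^c\Phi\leq dd^c\Phi_0$. Comparing \eqref{eq:TMA} with \eqref{eq:MA}, we find $\Phi\leq\widehat\Phi\leq\Phi_0+\delta$ there. This proves the first inequality. It implies $\Phi-\delta\leq P$, which gives the second.

Now pull \eqref{eq:TMA} back by $F_{\pm h}$, and use $F_{\pm h}^*\nu=e^{\pm h}\nu$. The concavity of $\log\det$ yields
\[
\log\frac{(dd^cA_h\Phi)^m}{\nu}\geq-XA_h\Phi+\ep(A_h\Phi-A_h\widehat\Phi).
\]
Let $v=A_h\Phi-\Phi$, which is smooth on $\oN$. Subtracting \eqref{eq:TMA} and using \eqref{eq:hat2}, we get
\[
\log\frac{(\omega+dd^cv)^m}{\omega^m}+Xv\geq\ep\big(v-\tfrac12h^2-\delta\big).
\]
By continuity this holds on all of $\oN$. At a maximum point of $v$ the left side is nonpositive, and the third inequality follows.
\end{proof}

The next estimate is the one that prevents the twisted solitons from degenerating.

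\begin{prop}\label{prop:lower}
There is $R(\ep)\geq16/\ep$, independent of $\delta$, such that for $R\geq R(\ep)$,
\begin{equation}\label{eq:lower}
\Phi(y,z)\geq\chi(x,z)-\tfrac12x^2+xy-\tfrac2R\qquad\text{for all }0<x\leq\tfrac R2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\psi$ be as in Lemma \ref{lem:Leg}, and put
\[
\Lambda=\chi-\tfrac12x^2,\qquad k(x)=\frac{e^{\ep(x-R/2)/4}}{R-x},\qquad W=\Lambda-k-\psi .
\]
Note that $k$, $k'$ and $k''$ are positive. Since $\Phi\geq\psi+xy$, and $k\leq2/R$ for $x\leq R/2$, it suffices to show that $W\leq0$.

The function $W$ is continuous on $(0,R)\times M$, and it tends to $-\infty$ uniformly as $x\to R$. By Lemma \ref{lem:Leg},
\[
\psi'-\rho=-\sigma\leq C_\Phi-d\log x .
\]
Since $d\leq n+1$, Proposition \ref{prop:sub}(4) shows that $W$ is increasing in $x$ on $(0,x_0]\times M$, for some $x_0>0$. So $W$ attains its maximum at a point $(x,z)\in(0,R)\times M$. By Remark \ref{rem:J}, $z\in U$.

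Suppose that $W(x,z)>0$, and let $y=-\psi'(x,z)$. At this point,
\begin{gather*}
y=k'-\Lambda'=x+k'-\chi',\qquad dd_z^c\chi\leq dd_z^c\psi,\\
-\psi''\leq1-\chi''+k''\leq(1+|\chi''|)(1+k'').
\end{gather*}
By \eqref{eq:Leg} and \eqref{eq:TMA},
\[
(dd^c_z\psi)^n=(-\psi'')\,e^{y-x+\ep(\Phi-\widehat\Phi)}dV .
\]
Combining these with Proposition \ref{prop:sub}(3), we obtain
\begin{equation}\label{eq:key}
\ep(\widehat\Phi-\Phi)(y,z)\leq k'+\log(1+k'').
\end{equation}
On the other hand, $W(x,z)>0$ gives
\begin{equation}\label{eq:pos}
\Phi(y,z)=\psi+xy<\Lambda(x,z)+xy-k .
\end{equation}
We derive a contradiction in two cases.

\emph{Case 1: $x\leq3R/4$.} Here $(R-x)^{-1}\leq\ep/4$, so $k'\leq\ep k/2$ and $k''\leq\ep k/2$. By \eqref{eq:hat1} and \eqref{eq:pos}, $\widehat\Phi-\Phi>k$. This contradicts \eqref{eq:key}.

\emph{Case 2: $x>3R/4$.} We apply \eqref{eq:hat1} with $x+\ell$ in place of $x$. By \eqref{eq:pos} and Proposition \ref{prop:sub}(4),
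\begin{align*}
\widehat\Phi-\Phi&>k+\ell k'+\big(\Lambda(x+\ell,z)-\Lambda(x,z)-\ell\Lambda'(x,z)\big)\\
&\geq k+\ell k'-C\ell^2R^{n+1},
\end{align*}
where $C$ depends only on $\chi$. As $\ep\ell=b\in[1,2]$, \eqref{eq:key} gives
\[
\ep k\leq\log(1+k'')+4C\ep^{-1}R^{n+1}.
\]
In this case $k\geq4e^{\ep R/16}/R$ and $(R-x)^{-1}\leq k$. Hence $k\geq1$ and $k''\leq5k^3$ for large $R$. The last inequality is therefore impossible once $R$ is large in terms of $\ep$.
\end{proof}

\section{The existence of steady K\"ahler--Ricci solitons}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\ep_j\to0$, $\delta_j\to0$ and $R_j\geq R(\ep_j)$. Let $\widehat\Phi_j$ and $\Phi_j$ be the corresponding functions from Section 4, and put $\omega^{(j)}=dd^c\Phi_j$ and $f_j=X\Phi_j$. All constants below are independent of $j$.

\textbf{Step 1: $C^0$ estimate.}
Apply \eqref{eq:lower} with $x=2$ and with $x\to0$. By Proposition \ref{prop:sub}(1), we get $\Phi_j-a\rho\geq2\max(\sigma,0)-C$. Hence
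\begin{equation}\label{eq:C0}
\Phi_j-\Psi_1\geq\lambda-C\quad\text{on }N .
\end{equation}
By \eqref{eq:hat1}, the functions $\widehat\Phi_j-a\rho$ are uniformly bounded above on compact subsets of $N^\circ$. Every point of $N$ has a neighborhood covered by small analytic discs whose boundaries lie in a compact subset of $N^\circ$. By the maximum principle on these discs, the upper bound extends to compact subsets of $N$. Since $\Phi_j\leq\widehat\Phi_j+\delta_j$, both $\Phi_j-a\rho$ and $\widehat\Phi_j-a\rho$ are locally uniformly bounded on $N$. In particular,
\begin{equation}\label{eq:vanish}
\ep_j(\Phi_j-\widehat\Phi_j)\to0\quad\text{locally uniformly on }N .
\end{equation}

\textbf{Step 2: uniform Laplace estimate.}
Let $\theta=dd^c\Psi_1$, a fixed K\"ahler form on $\oN$. Put $T=\tr_{\omega^{(j)}}\theta$ and $\Delta'=\Delta_{\omega^{(j)}}+X$. By \eqref{eq:eta}, Lemma \ref{lem:CL} applies with $K=0$, so
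\[
\Delta'\log T\geq-C_1-C_1T .
\]
Moreover $\Delta'(\Phi_j-\Psi_1)=m-T+f_j-X\lambda\leq m-T+f_j$. Therefore the function
\[
Z=\log T-(C_1+1)(\Phi_j-\Psi_1)
\]
satisfies $\Delta'Z\geq T-C(1+f_j)$.

For each $j$, $T$ is bounded on $\oN$. So by \eqref{eq:C0}, $Z$ attains its maximum at a point $p\in N$, and $T\leq C(1+f_j)$ at $p$. By \eqref{eq:TMA} and Proposition \ref{prop:upper},
\[
e^{f_j}\leq C\,\frac{\nu}{\theta^m}\,\frac{\theta^m}{(\omega^{(j)})^m}\leq Ce^{b\lambda}T^m .
\]
Hence $T\leq C(1+\lambda+\log T)$ at $p$, which gives $T\leq C(1+\lambda)$ there. With \eqref{eq:C0} we conclude that $Z\leq C$ on $N$.

By Step 1, $T$ is now locally uniformly bounded. Since $f_j\geq0$, we also have $(\omega^{(j)})^m\leq C\nu$. Thus for every compact set $K\subset N$,
\begin{equation}\label{eq:C2}
C_K^{-1}\theta\leq\omega^{(j)}\leq C_K\theta\quad\text{on }K .
\end{equation}

\textbf{Step 3: the limit.}
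By Step 1 and \eqref{eq:C2}, a subsequence of $\Phi_j-a\rho$ converges in $C^{1,\alpha}_{loc}(N)$. Call the limit $u=\Phi-a\rho$. By \eqref{eq:vanish}, $\Phi$ is a weak solution of \eqref{eq:MA}. It has locally bounded Laplacian, and the right side of \eqref{eq:MA} is H\"older continuous. By Theorem \ref{thm:reg}(1) and Schauder estimates, $u$ is smooth.

So $\omega_s=dd^c\Phi$ is a K\"ahler metric on $N$ solving \eqref{eq:steady}. In case (i) it equals $a\pi^*\omega_0+dd^cu$, so it lies in the required class. Propositions \ref{prop:upper} and \ref{prop:lower} give
\begin{equation}\label{eq:sand}
\chi(x,z)-\tfrac12x^2+xy\leq\Phi\leq\Phi_0\quad\text{for all }x>0,
\end{equation}
and $A_h\Phi\leq\Phi+h^2/2$ for all $h$. Letting $h\to0$, we get $X^2\Phi\leq1$.

\textbf{Step 4: completeness.}
The function $f=X\Phi\geq0$ satisfies $|\nabla f|^2=2X^2\Phi\leq2$. By \eqref{eq:sand}, for every $x>0$ we have $u\geq x\sigma-C_x$. The function $u$ is convex in $\sigma$, and it is bounded on the compact set $\{\sigma=0\}$. So for $\sigma>0$,
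\[
f\geq\frac{u(\sigma,z)-u(0,z)}{\sigma}\geq x-\frac{C_x'}{\sigma}.
\]
Since $x$ is arbitrary, $f$ is proper. A Riemannian manifold with a proper Lipschitz function is complete.

\textbf{Step 5: behavior at infinity.}
On $N^\circ$, put $\Phi^h=F_h^*\Phi-hy-h^2/2$. This function also solves \eqref{eq:MA}, and $dd^c\Phi^h=F_h^*\omega_s$. Taking $x=y+h$ in \eqref{eq:sand}, we find
\[
\tfrac12y^2+\chi(y+h,z)\leq\Phi^h\leq\Phi_0\qquad\text{when }y+h>0 .
\]
By Proposition \ref{prop:sub}(2), $\Phi^h\to\Phi_0$ locally uniformly as $h\to+\infty$. Theorem \ref{thm:reg}(2) now gives \eqref{eq:asym}.
\end{proof}

\section{Some consequences: symmetry and ancient flows}

We first record a standard fact.

\begin{lem}\label{lem:finite}
The group $\Aut(M,D)$ of automorphisms of $M$ preserving $D$ is finite.
\end{lem}

\begin{proof}
It is a linear algebraic group. Since $K_M+D$ is trivial, its Lie algebra is
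\[
H^0(T_M(-\log D))\cong H^0(\Omega_M^{n-1}(\log D)).
\]
We have $H^0(\Omega^{n-1}_M)=0$. By the residue sequence, the Lie algebra is therefore the kernel of $H^0(\Omega_D^{n-2})\to H^1(\Omega_M^{n-1})$. If $n=2$, this map sends $1$ to a nonzero multiple of $c_1(D)$. If $n\geq3$, its source vanishes by the Lefschetz hyperplane theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Let $\Gamma:(N,\omega_s)\to(N,\omega_{s'})$ be a holomorphic isometry, and let $f$ and $\tilde f$ be the two soliton potentials. Both $f$ and $\Gamma^*\tilde f$ have Hessian equal to the Ricci tensor. So $Y=\nabla(f-\Gamma^*\tilde f)$ is parallel, and $\nabla^2f(Y,Y)=\Ric(Y,Y)=0$.

Suppose that $Y\neq0$. Along an integral curve of $Y$, the function $f$ is affine and nonnegative, hence constant. The function $f-\Gamma^*\tilde f$ is unbounded along the same curve, so the curve leaves every compact set. This contradicts the properness of $f$. Therefore $Y=0$. Both potentials have minimum $0$, so $\Gamma^*\tilde f=f$. It follows that $\Gamma$ commutes with the $\CC^*$-action and induces some $\gamma\in\Aut(M)$.

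Let $\psi=\inf_y(\Phi-xy)$, with $\Phi$ the potential of $\omega_s$. The K\"ahler quotient of $\omega_s$ at the level $f=x$ is $dd^c_z\psi(x,\cdot)$. By \eqref{eq:sand},
\[
\chi\leq\psi+\tfrac12x^2\leq\varphi_0 .
\]
So these quotients converge weakly on $U$ to $\omega_{TY}$ as $x\to\infty$. The same holds for $s'$, and $\gamma$ identifies the two families of quotients. Hence $\gamma$ identifies the two Tian--Yau metrics on a dense open set. Comparing their volume forms, we get $s'=e^{\im\vartheta}\gamma_*s$.

If $s'=s$, then $\gamma\in\Aut(M,D)$. If in addition $\gamma$ is the identity, then $\Gamma$ is multiplication by a constant, which has modulus one because $\Gamma$ preserves $f$. By Lemma \ref{lem:finite}, $S^1$ has finite index. The same lemma shows that $\gamma_*s=cs$ forces $|c|=1$. So already the metrics $\omega_{cs}$, $c>0$, are pairwise distinct up to holomorphic isometry.
\end{proof}

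\begin{proof}[Proof of Theorem \ref{thm:ancient}]
Take $\chi$ from Proposition \ref{prop:sub} with $a=0$, and put $x=-t$. For $\varphi=x\rho+v$ with $v(x,\cdot)\in C^\infty(M)$, consider
\begin{equation}\label{eq:flow}
\varphi'=-\log\frac{(dd^c_z\varphi)^n}{dV},\qquad\text{that is,}\qquad
\partial_tv=\log\frac{(x\omega_0+dd^cv)^n}{e^{-\rho}dV}.
\end{equation}
If $v$ is a solution, then $\omega(t)=x\omega_0+dd^cv$ solves the K\"ahler--Ricci flow on $M$.

The function $\chi(j,\cdot)-j\rho$ is continuous and $j\omega_0$-plurisubharmonic on $M$. By \cite{BK} and Dini's theorem, we can choose smooth K\"ahler initial data at $x=j$ with
\[
\chi(j,\cdot)\leq\varphi^{(j)}(j,\cdot)\leq\chi(j,\cdot)+\tfrac1j .
\]
By Cao \cite{Cao85}, the solution $\varphi^{(j)}=x\rho+v^{(j)}$ of \eqref{eq:flow} exists for $0<x\leq j$. We claim that
\begin{equation}\label{eq:flowsand}
\chi\leq\varphi^{(j)}\leq\varphi_0+\tfrac1j .
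\end{equation}

Fix $x_0>0$ and $\delta>0$. Suppose that $\chi-\varphi^{(j)}-\delta(j-x)$ has a positive maximum on $[x_0,j]\times M$. At the maximum point, $x<j$, and $z\in U$ by Remark \ref{rem:J}. There the $x$-derivative is nonpositive, and $dd^c\chi\leq dd^c\varphi^{(j)}$. But by Proposition \ref{prop:sub}(3) and \eqref{eq:flow}, this derivative is at least $\delta$. This contradiction proves the lower bound. The upper bound follows in the same way from the function $\varphi^{(j)}-\varphi_0-\frac1j-\delta(j-x)$, which tends to $-\infty$ along $D$.

By \eqref{eq:flowsand}, $v^{(j)}$ is bounded below on compact $x$-intervals. It is also bounded above there, being $x\omega_0$-plurisubharmonic and bounded above on a fixed open set. For the K\"ahler--Ricci flow on a compact manifold, a uniform bound for the potential on a compact time interval gives bounds for the metric and all its derivatives away from the initial time \cite{GZ}. So a subsequence converges smoothly to a solution $\varphi=x\rho+v$ on $(0,\infty)\times M$, with
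\[
\chi\leq\varphi\leq\varphi_0 .
\]
The function $\varphi_0$ is a stationary solution of \eqref{eq:flow} on $U$. So Proposition \ref{prop:sub}(2) and Theorem \ref{thm:reg}(2) show that $\omega(t)\to\omega_{TY}$ in $C^\infty_{loc}(U)$.

Finally, differentiating \eqref{eq:flow} gives $v''=-S$, where $S=\tr_\omega\Ric(\omega)$. If the last assertion of the theorem failed, two integrations would give $\min_Mv(x,\cdot)\geq-o(x^{n+1})$ as $x\to\infty$. However, at a point where $\rho=(x/2A)^n$, \eqref{eq:TY} gives
\[
v\leq\varphi_0-x\rho\leq-\tfrac12(2A)^{-n}x^{n+1}+Cx .
\]
This is a contradiction.
\end{proof}

\end{document}
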